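# Flat fronts and holomorphic curves with prescribed monodromy and topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve two global existence problems for flat fronts in hyperbolic space. A representation of a closed surface group of genus at least two is the holonomy of a flat front if and only if it is non-elementary and lifts to $SL_2(\mathbb C)$. A complete flat front of genus $g$ with $n$ embedded regular ends exists if and only if $4g\le (n-2)^2$. The proof of the first result also solves the Riemann–Hilbert problem for irreducible $\mathfrak{sl}_2$-systems: their monodromies are exactly the non-elementary representations. Hence every compact quotient of $SL_2(\mathbb C)$ contains holomorphic curves of every genus $g\ge2$.

## 1. Introduction

The only complete flat surfaces in $\mathbb H^3$ are horospheres and cylinders. The global theory therefore concerns *flat fronts*, which may have wave-front singularities [GMM, KUY]. Kokubu, Rossman, Umehara and Yamada [KRUY2] determined the shapes of their regular ends and proposed a flux as a tool for global questions. We address the question of which flat fronts exist.

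Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and put $\pi=\pi_1\Sigma$. A representation of $\pi$ in $SL_2(\mathbb C)$ or $PSL_2(\mathbb C)$ is *elementary* if it fixes a point of $\mathbb H^3\cup\partial\mathbb H^3$ or preserves a pair of points of $\partial \mathbb H^3$.

### Closed flat fronts

There is no closed flat front in $\mathbb H^3$ [KUY]. In hyperbolic 3-manifolds, tubes about closed geodesics and cusp sections give flat tori. We know of no earlier existence theorem in higher genus.

**Theorem A.** *Let $\rho:\pi\to PSL_2(\mathbb C)$. There is a $\rho$-equivariant flat front $\widetilde\Sigma\to\mathbb H^3$ if and only if $\rho$ is non-elementary and lifts to $SL_2(\mathbb C)$. In that case there are infinitely many, inducing pairwise non-isomorphic complex structures on $\Sigma$, whose only singularities are cuspidal edges and swallowtails.*

**Corollary A′.** *A continuous map from $\Sigma$ to a complete orientable hyperbolic 3-manifold is homotopic to a flat front if and only if the image of $\pi$ is non-abelian. In particular, every closed orientable hyperbolic 3-manifold contains closed flat fronts of every genus $g\geq 2$.*

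### Holomorphic curves in quotients of $SL_2(\mathbb C)$

An *$\mathfrak{sl}_2$-system* on a compact Riemann surface $X$ is a holomorphic $\mathfrak{sl}_2(\mathbb C)$-valued 1-form $A$. A solution $E:\widetilde X\to SL_2(\mathbb C)$ of $dE=EA$ satisfies $E(\gamma z)=\rho(\gamma)E(z)$, and $\rho$ is called the *monodromy*. The problem of finding the possible monodromies goes back to Ghys (see [Gh, CDHL]). It contains the question of Ghys, Huckleberry–Winkelmann and Margulis on curves of genus at least two in compact quotients $\Gamma\backslash SL_2(\mathbb C)$.

Local results were proved in [CDHL, BD]. Biswas, Dumitrescu, Heller and Heller realized certain symmetric real representations and found the first quotient containing such a curve [BDHH1, BDHH2]. The best previous result is that of Lin and Marković [LM]: every *discrete faithful* representation is a monodromy. They deduce that every compact quotient receives non-constant holomorphic maps from curves of sufficiently large genus.

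**Theorem B.** *An irreducible representation $\rho:\pi\to SL_2(\mathbb C)$ is the monodromy of an $\mathfrak{sl}_2$-system on some Riemann surface marked by $\Sigma$ if and only if it is non-elementary. In that case infinitely many non-isomorphic Riemann surfaces occur.*

**Corollary B′.** *Let $\Gamma\subset SL_2(\mathbb C)$ be a non-elementary discrete group, for instance a cocompact lattice. Every homomorphism $\pi\to\Gamma$ with non-elementary image is induced by a generically injective holomorphic immersion $X\to\Gamma\backslash SL_2(\mathbb C)$. For every $g\ge2$, this threefold contains infinitely many pairwise non-birational compact curves of geometric genus $g$. For $g=2$ they can be taken Legendrian.*

Lin and Marković also show that their Riemann surfaces are dense in moduli space. We do not recover this, since ours are close to nodal curves.

### Complete flat fronts

A complete flat front of genus one with five embedded ends was found in [KUY]. Examples of genus $g$ with $4g+1$ embedded ends were constructed in [KRUY1]. That paper asks whether genus $g\ge1$ is possible with $2g+2$ embedded ends. The answer is yes, and the least possible number of embedded regular ends is $2+\lceil2\sqrt g\,\rceil$.

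**Theorem C.** *Let $g\ge0$ and $n\ge1$. There is a complete flat front in $\mathbb H^3$ of genus $g$ with exactly $n$ ends, all regular and embedded, if and only if $4g\le(n-2)^2$.*

### Method

At a cylindrical end of multiplicity $m$ as in [KRUY2], the Hopf differential has leading term $\lambda^2dz^2/z^2$ with $\lambda=m/2$. For Theorems A and B we allow $\lambda$ to be non-real, and glue spheres with three such ends. A neck with plumbing parameter $t$ contributes a factor $t^\lambda$ to the monodromy. Because $\lambda\notin\mathbb R$, this factor takes any prescribed non-zero value for arbitrarily small $t$. A perturbation argument therefore reaches every non-elementary representation.

The use of pants follows Gallo, Kapovich and Marden [GKM], who proved the analogue of Theorem A for projective structures. The factor $t^\lambda$ is familiar from Jimbo's work on Painlevé VI [Ji]. Lemma 5.1 is a complex version of a special case of the generic rigidity of triangulated spheres [Gl]. Theorem C is proved independently, by opening nodes between horospheres. Traizet [Tr] used that idea for surfaces of mean curvature one.

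## 2. Flat fronts and the necessary conditions

A front is a map $f$ with a unit normal $\nu$ such that $(f,\nu)$ is a Legendrian immersion into $T^1\mathbb H^3=SL_2(\mathbb C)/U(1)$. Here $U(1)$ is the diagonal unitary subgroup. Equivariance always refers to the pair $(f,\nu)$.

We use the following facts ([KUY, §2], [KRUY2, §1]). A simply connected front is flat exactly when, for some complex structure, it is the projection of a holomorphic immersion $\mathcal E$ into $SL_2(\mathbb C)$ that is *Legendrian*:
$$\mathcal E^{-1}d\mathcal E=\begin{pmatrix}0&\theta\\ \omega&0\end{pmatrix}.$$
The complex structure is unique, and $\mathcal E$ is unique up to a constant right factor in $U(1)$. We have $f=\mathcal E\mathcal E^*$ and $ds^2=|\omega+\bar\theta|^2$. The singular set is $\{|\omega|=|\theta|\}$, and the Hopf differential is $Q=\omega\theta$. Passing to a parallel front preserves the complex structure and replaces $(\omega,\theta)$ by $(e^s\omega,e^{-s}\theta)$, for any $s\in\mathbb R$.

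**Lemma 2.1.** *Let $X$ be compact and let $E:\widetilde X\to SL_2(\mathbb C)$ be holomorphic. Suppose $E(\gamma z)=\rho(\gamma)E(z)\chi(\gamma)^{-1}$ with $\chi$ unitary. If $\rho$ is unitary, then $E$ is constant. If $\rho$ is upper (lower) triangular, then the bottom (top) row of $E$ spans a constant line.*

*Proof.* In the first case the subharmonic function $\sum|E_{ij}|^2$ descends to $X$. It is therefore constant, and taking its Laplacian gives $dE=0$.

In the second case let $(C,D)$ be the row in question. Deck transformations multiply $|C|^2+|D|^2$ by constants. So $i\partial\bar\partial\log(|C|^2+|D|^2)$ is an exact form on $X$. It is also the pullback of the Fubini–Study form by $[C:D]$, so this map is constant. ∎

**Necessity in Theorem A.** An equivariant flat front satisfies $\mathcal E(\gamma z)=\rho(\gamma)\mathcal E(z)\chi(\gamma)^{-1}$ in $PSL_2(\mathbb C)$, for a homomorphism $\chi:\pi\to U(1)/\{\pm1\}$. Since $H_1(\Sigma,\mathbb Z)$ is free, $\chi$ lifts to $U(1)$. Then $\gamma\mapsto\mathcal E(\gamma z)\chi(\gamma)\mathcal E(z)^{-1}$ is a lift of $\rho$.

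By Lemma 2.1, $\rho$ fixes no point of $\mathbb H^3$. If it is elementary, then after conjugating and passing to a cover of degree at most two it is upper triangular. The bottom row of $\mathcal E$ is then proportional to a constant vector $(c_1,c_2)\neq0$. The equations $dC=D\omega$ and $dD=C\theta$ give $c_2^2\omega=c_1^2\theta$. Hence $|\omega|^2+|\theta|^2$ is a flat Riemannian metric on a closed surface of genus at least two, which is impossible. ∎

**Necessity in Theorem B.** Apply Lemma 2.1 with $\chi=1$. A unitary monodromy is trivial. If $\rho$ is irreducible and preserves a pair of points, we may assume that a subgroup of index two is diagonal and the other elements are antidiagonal. The two rows of $E$ then span two distinct constant lines. An antidiagonal $\rho(\gamma)$ would interchange them, a contradiction. ∎

## 3. Pants decompositions

We use two classical facts about $a,b\in SL_2(\mathbb C)$ with $(\operatorname{tr}a,\operatorname{tr}b,\operatorname{tr}ab)=(x,y,z)$. The pair is reducible exactly when $x^2+y^2+z^2-xyz=4$. Otherwise these traces determine the pair up to conjugation.

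Call a pants decomposition of $\Sigma$ *good* for $\rho$ if every cuff has trace outside $[-2,2]$ and $\rho$ is irreducible on every pair of pants.

**Lemma 3.1.** *Let $\rho:\pi\to SL_2(\mathbb C)$ be non-elementary. Every connected trivalent graph with $2g-2$ vertices is the dual graph of a good pants decomposition.*

*Proof.* By [GKM, Part A], there is a decomposition in which each pants group maps isomorphically onto a Schottky group. Le Fils [LF] showed that this statement has exceptions for $PSL_2(\mathbb C)$, namely the pentagon representations in genus two. These do not lift to $SL_2(\mathbb C)$, so they do not occur here (see also [DLS]). Thus a good decomposition exists.

Any two pants decompositions are connected by elementary moves [HT]. A move in a one-holed torus does not change the dual graph. The other kind of move replaces the middle cuff $\gamma$ of a four-holed sphere by a curve $\delta$ meeting it twice. Twisting $\delta$ along $\gamma$ does not change the resulting graph. Decompositions with isomorphic dual graphs differ by a homeomorphism. So it suffices to show that such a move preserves goodness after enough twists.

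Write the group of the four-holed sphere as $\langle a,b,c,d\mid abcd=1\rangle$, with $\gamma=ab$ and $\delta=bc$. The twisted curves are $\delta_n=b\gamma^nc\gamma^{-n}$. Use the same letters for the images under $\rho$, and conjugate so that $\gamma=\operatorname{diag}(m,m^{-1})$ with $|m|>1$. The pairs $(b,\gamma)$ and $(c,\gamma)$ are irreducible, so the off-diagonal entries of $b$ and $c$ are non-zero. Therefore
$$\operatorname{tr}\delta_n=b_{11}c_{11}+b_{22}c_{22}+m^{2n}b_{21}c_{12}+m^{-2n}b_{12}c_{21}\longrightarrow\infty .$$
Each new pair of pants has boundary traces $(x,y,\operatorname{tr}\delta_n)$ with $x,y$ independent of $n$. Both are irreducible for large $n$. ∎

## 4. Gluing with prescribed monodromy

Let $\mathcal G$ be a connected trivalent graph with $2g-2$ vertices. Orient its $3g-3$ edges, and let $e^+$ and $e^-$ be the initial and terminal halves of an edge $e$. A *flow* with values in a vector space $V$ is a family $(R_e)$ in $V$ such that, with $R_{e^\pm}=\pm R_e$, the three vectors at each vertex sum to zero. Flows form the space $Z(V)=H_1(\mathcal G,V)$.

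### The curves

For each vertex $v$, take a Riemann sphere $S_v$ with three marked points, indexed by the half-edges $h$ at $v$. Choose Möbius coordinates $z_h$ centred at these points such that the discs $\{|z_h|\le2\}$ are disjoint. For small $t\in\mathbb C^{3g-3}$, form a curve $X_t$ from the pieces
$$U_v=S_v\setminus\bigcup_h\{|z_h|\le\tfrac12\},\qquad V_e=\{(x,y):|x|,|y|<2,\ xy=t_e\}.$$
We identify $x=z_{e^+}$ where $|x|>\frac12$, and $y=z_{e^-}$ where $|y|>\frac12$. This is a proper flat family of nodal curves. The curve $X_t$ is smooth of genus $g$ when all $t_e\ne0$.

Its dualizing sheaf $K$ is generated on $V_e$ by $dx/x=-dy/y$. For a power series $F=\sum F_{jk}x^jy^k$, we have on $xy=t_e$
$$F\,\frac{dx}x=\Big(\sum_jF_{jj}t_e^j\Big)\frac{dx}x+d\Big(\sum_{j\ne k}\frac{F_{jk}}{j-k}x^jy^k\Big).\tag{4.1}$$

We use Grauert's theorem [BHPV, I.8]: for a line bundle on such a family, $h^0$ of the fibres is upper semicontinuous, and where it is constant the spaces of sections form a holomorphic vector bundle, compatibly with base change.

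Here $h^0(X_t,K)=g$, and residues identify $H^0(X_0,K)$ with $Z(\mathbb C)$. So for small $t$ and $r\in Z(\mathbb C)$ there is a unique $\alpha(t,r)\in H^0(X_t,K)$ with
$$\frac1{2\pi i}\oint_{|z_{e^+}|=1}\alpha(t,r)=r_e\quad\text{for all }e .$$
It depends holomorphically on $(t,r)$. We use the same notation for matrix-valued flows.

### Markings

Put $P_v=S_v\setminus\bigcup_h\{|z_h|<1\}$. Given a pants decomposition with dual graph $\mathcal G$, identify the oriented surface $\Sigma$ with the union of the $P_v$ and one cylinder $[0,1]\times\mathbb R/\mathbb Z$ for each edge. The point $(0,\phi)$ is attached at $z_{e^+}=e^{2\pi i\phi}$, and $(1,\phi)$ at $z_{e^-}=e^{-2\pi i\phi}$. Call the segment $\phi=0$ the *arc* of $e$.

A choice of logarithms $t_e=\exp\tau_e$ gives a marking $\Sigma\to X_t$. It is the identity on each $P_v$, and is $(s,\phi)\mapsto x=\exp(s\tau_e+2\pi i\phi)$ on the cylinders.

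### Twisted systems

A *twisted system* on $X_t$ consists of matrices $k_e\in SL_2(\mathbb C)$ and sections $A_v$, $A_e$ of $K\otimes\mathfrak{sl}_2$ over $U_v$, $V_e$. We require $A_e=A_v$ on the overlap at $e^+$, and $A_e=k_e^{-1}A_vk_e$ on the overlap at $e^-$.

Solutions of $dE=EA$ are continued across these overlaps by $E_e=E_v$ and $E_e=E_vk_e$ respectively. Their rows form a local system, so monodromy is defined as before. When all $k_e=I$ we have an $\mathfrak{sl}_2$-system. Put $H=\operatorname{diag}(1,-1)$.

**Proposition 4.1.** *Suppose $\rho$ has a good pants decomposition with dual graph $\mathcal G$ and cuffs $\gamma_e$. Choose $\lambda=(\lambda_e)$ with*
$$2\cos2\pi\lambda_e=\operatorname{tr}\rho(\gamma_e),\qquad\operatorname{Im}\lambda_e>0.\tag{4.2}$$
*Let $A(t,\mu,r)$ be twisted systems on $X_t$, holomorphic in $(t,\mu,r)$ on a neighbourhood $\mathcal O$ of $(0,\lambda,0)$ in $\mathbb C^{3g-3}\times\mathbb C^{3g-3}\times\mathbb C^m$. Assume that for $t=0$ the residue at the node $e$ has eigenvalues $\pm\mu_e$.*

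*Then there is a closed ball $\mathcal B$ about $0\in\mathbb C^m$ and, for every large integer $N$, continuous maps $\tau,\mu:\mathcal B\to\mathbb C^{3g-3}$ such that:*

1. *$\tau_e(r)=-2\pi iN/\lambda_e+O(1)$, uniformly in $r$ and $N$;*
2. *with $t=\exp\tau(r)$, the point $(t,\mu(r),r)$ lies in $\mathcal O$, and $A(t,\mu(r),r)$ has monodromy $\rho$ in the marking given by $\tau(r)$.*

Assertion 1 gives
$$\operatorname{Re}\tau_e=-\kappa_eN+O(1),\qquad \kappa_e=2\pi\operatorname{Im}\lambda_e/|\lambda_e|^2>0.\tag{4.3}$$
So as $N\to\infty$ the curves $X_t$ leave every compact subset of moduli space. Infinitely many of them are pairwise non-isomorphic.

*Proof.* **Step 1: a normal form on each neck.** Write $A_e=B(x,y)\,dx/x$. The matrix $B$ is holomorphic in $x$, $y$ and the parameters other than $t_e=xy$. Let $D=x\partial_x-y\partial_y$. We claim that near $x=y=0$ there are holomorphic functions $W(x,y)\in SL_2(\mathbb C)$ and $\Lambda_e(xy)$, with $\Lambda_e$ close to $\lambda_e$, such that
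$$DW=WB-\Lambda_eHW.\tag{4.4}$$
Both depend holomorphically on the other parameters.

After a constant conjugation, which can be absorbed in $W$, we have $B=\lambda_eH+b$ with $b$ vanishing at the base point. Work in the Banach algebra of matrix power series with norm $\sum\|b_{jk}\|\varepsilon^{j+k}$. The norm of $b$ is as small as we wish if $\varepsilon$ and the parameter neighbourhood are small.

We first solve $DW=WB-LW$ with $W=I+w$ and $L=\lambda_eH+\ell$. Here $\ell$ is a diagonal series in $xy$, and the diagonal entries of $w$ contain no monomial $(xy)^j$. The equation reads
$$Dw+\lambda_e[H,w]+\ell=b+wb-\ell w.$$
The left side multiplies the monomials $x^jy^k$ of $w$ by $j-k\ne0$ on the diagonal, and by $j-k\pm2\lambda_e$ off it. The term $\ell$ supplies the remaining monomials. Since $\lambda_e\notin\mathbb R$, this linear map has a bounded inverse, with norm independent of $\varepsilon$. The contraction principle gives a small solution $(w,\ell)$, holomorphic in the parameters.

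Now $D\log\det W=-\operatorname{tr}L$. The left side contains no monomial $(xy)^j$, and the right side contains no others. So both vanish. Thus $L=\Lambda_eH$, and $\det W$ is a function of $xy$. Dividing $W$ by $\sqrt{\det W}$ proves the claim.

By (4.4), the matrices
$$F_e^+=x^{\Lambda_eH}W,\qquad F_e^-=y^{-\Lambda_eH}W$$
are solutions on the neck. Take $F_e^+$ near $x=\varepsilon/2$ with the principal logarithm, and continue it along the real axis to $x=1$. Treat $F_e^-$ in the same way using $y$. This gives solutions at the two endpoints of the arc of $e$. They depend holomorphically on $(t,\mu,r)$, *including at $t_e=0$*.

Going once around the boundary circle in the direction of increasing $\phi$ multiplies each of them on the left by $e^{2\pi i\Lambda_eH}$. If $t_e=\exp\tau_e$, then $\log x+\log y=\tau_e$ along the arc. Hence
$$F_e^+\text{ continues along the arc to }e^{\tau_e\Lambda_eH}F_e^- .\tag{4.5}$$

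**Step 2: the cuffs.** Evaluating (4.4) at $x=y=0$ shows that $\Lambda_e=\mu_e$ when $t=0$. The implicit function theorem gives a holomorphic $\mu(t,r)$, with $\mu(0,0)=\lambda$, for which $\Lambda_e=\lambda_e$ for all $e$. We use this $\mu$ from now on.

**Step 3: the pants.** Let $\mathbb V$ be the rank two local system on $\Sigma$, with volume form, defined by $\rho$. On the fixed surface $P_v$, the row solutions form a local system $\mathbb S_v(t,r)$. It depends holomorphically on $(t,r)$ in a full neighbourhood of $(0,0)$.

By Step 2, $\mathbb S_v(t,r)$ has the same boundary traces as $\mathbb V|_{P_v}$, which is irreducible. So the two are isomorphic. By Schur's lemma, the intertwiners form the one-dimensional kernel of a matrix depending holomorphically on $(t,r)$. We can therefore choose volume-preserving isomorphisms $\iota_v:\mathbb V|_{P_v}\to\mathbb S_v(t,r)$ holomorphically near $(0,0)$.

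Along the arc of $e$, fix a unimodular flat frame $f_e$ of $\mathbb V$ whose monodromy in the $\phi$ direction is $e^{2\pi i\lambda_eH}$. At the two endpoints, its images under the maps $\iota_v$ have the same monodromy as $F_e^\pm$. This monodromy has distinct eigenvalues. So the images are $e^{u_e^\pm H}F_e^\pm$, with $u_e^\pm$ holomorphic near $(0,0)$.

Put $u_e=u_e^--u_e^+$. By (4.5), the maps $\iota_v$ agree along all the arcs if
$$\lambda_e\tau_e\equiv u_e(t,r)\pmod{2\pi i\mathbb Z}\quad\text{for all }e.\tag{4.6}$$
The fundamental group of the union of the pants and arcs surjects onto $\pi$. Hence (4.6) implies that the monodromy is $\rho$.

**Step 4: solving (4.6).** The map
$$(t,r)\longmapsto\big((t_e\exp(-u_e(t,r)/\lambda_e))_e,\ r\big)$$
is biholomorphic near the origin. The non-zero numbers $\exp(-2\pi iN/\lambda_e)$ tend to $0$ as $N\to\infty$. So for $r$ in a small fixed ball and $N$ large, there is a small $t(r)$, continuous in $r$, with
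$$t_e\exp(-u_e(t,r)/\lambda_e)=\exp(-2\pi iN/\lambda_e).$$
Set $\tau_e=(u_e(t,r)-2\pi iN)/\lambda_e$. Then $\exp\tau_e=t_e$, and both (4.6) and assertion 1 hold. ∎

## 5. Existence of $\mathfrak{sl}_2$-systems

We need a flow of residues with prescribed eigenvalues. The function $q(R)=-\det R$ is a non-degenerate quadratic form on $\mathfrak{sl}_2$, and $R$ has eigenvalues $\pm\sqrt{q(R)}$. Define
$$\mathbf q:Z(\mathfrak{sl}_2)\to\mathbb C^{3g-3},\qquad \mathbf q(R)=(q(R_e))_e.$$

**Lemma 5.1.** *For each $g\ge2$ there are a connected loopless trivalent graph with $2g-2$ vertices and a flow $R$ on it such that:*

(a) *$\mathbf q$ is a submersion at $R$;*

(b) *the three vectors at each vertex $v$ span a plane $\Pi_v$;*

(c) *if $g\ge3$, these planes are pairwise distinct.*

*Proof.* For $g=2$, join two vertices by three edges carrying $R_1$, $R_2$ and $-R_1-R_2$, with $R_1,R_2$ independent. Up to a linear isomorphism, $\mathbf q$ is the Gram matrix of $(R_1,R_2)$. This is a submersion at every independent pair.

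To pass from $g$ to $g+1$, choose a vertex $v$. Write its three vectors as $Y_{i+1}-Y_i$, where $i\in\mathbb Z/3$ and $Y_1=0$. Replace $v$ by a cyclically oriented triangle whose edges carry $Y-Y_1$, $Y-Y_2$ and $Y-Y_3$. Flows on the new graph correspond in this way to pairs consisting of an old flow and a vector $Y\in\mathfrak{sl}_2$.

Choose $Y$ so that no $Y-Y_i$ lies in any old plane. In particular $Y\notin\Pi_v$, so the three vectors $Y-Y_i$ are independent. The new differential $d\mathbf q$ is block triangular. Its new diagonal block is $\dot Y\mapsto(2\langle Y-Y_i,\dot Y\rangle)_i$, which is invertible. The three new planes differ from each other and from the old ones. The surviving old planes are distinct by induction; when $g=2$, only one survives. ∎

**Sufficiency in Theorem B.** By Lemma 3.1, there is a good decomposition whose dual graph is that of Lemma 5.1. Conditions (a)–(c) define a non-empty Zariski open set $\Omega\subset Z(\mathfrak{sl}_2)$. By (a) and Chevalley's theorem, $\mathbf q(\Omega)$ contains a non-empty Zariski open set.

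Condition (4.2) is preserved when arbitrary integers are added to the $\lambda_e$. The resulting vectors $(\lambda_e^2)$ form a product of infinite sets, which is Zariski dense. So we may choose $\lambda$ with $(\lambda_e^2)\in\mathbf q(\Omega)$.

By (a), there is a holomorphic family $R(\mu)\in\Omega$, for $\mu$ near $\lambda$, with $q(R_e(\mu))=\mu_e^2$. Apply Proposition 4.1 with $m=0$, all $k_e=I$, and $A(t,\mu)=\alpha(t,R(\mu))$. ∎

**Proof of Corollary B′.** If $\rho(\pi)\subset\Gamma$, the solution $E$ descends to a holomorphic map $F:X_t\to\Gamma\backslash SL_2(\mathbb C)$ inducing $\rho$. It pulls the Maurer–Cartan form back to $A$.

On each sphere $S_v$, the bundle $K$ has degree one. By (b), the section $A(0,\lambda)$ of $K\otimes\mathfrak{sl}_2$ vanishes nowhere, and its projectivization maps $S_v$ isomorphically onto the line $\mathbb P(\Pi_v)$. After shrinking $\mathcal O$, all the forms $A(t,\mu)$ vanish nowhere. So $F$ is an immersion.

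Suppose that $F$ has degree greater than one onto the normalization $X'$ of its image. If $g=2$, then $X'$ has genus at most one, so $\rho$ is abelian, a contradiction.

If $g\ge3$, note that $[A]:X_t\to\mathbb P^2$ factors through $X'$. By (c), some point of $U_v$ is the only preimage of its image under $[A(0,\lambda)]$. Take a small disc $\Delta_0\subset U_v$ about it and a much smaller ball about its image. For parameters near $(0,\lambda)$, the map $[A]$ is injective on $\Delta_0$, and the preimage of the ball is a non-empty subset of $\Delta_0$. So $[A]$ is generically injective, again a contradiction.

The group $\Gamma$ contains a Schottky group of rank two, and $\pi$ surjects onto this free group. So curves of every genus $g\geq2$ occur, in infinitely many birational classes by (4.3).

Finally, when $g=2$ the form $A$ takes values in a plane of $\mathfrak{sl}_2$. A plane on which $q$ is degenerate is a Borel subalgebra, and this is excluded because $\rho$ is irreducible. A non-degenerate plane is conjugate to the off-diagonal matrices. Hence a right translate of $F$ is Legendrian. ∎

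## 6. Existence of closed flat fronts

Let $\rho:\pi\to SL_2(\mathbb C)$ be non-elementary. Fix a good decomposition with a loopless dual graph, and fix $\lambda$ as in (4.2). We construct a twisted system with monodromy $\rho$ and diagonal $k_e$, whose diagonal part has unitary monodromy. The auxiliary parameter $r\in Z(\mathbb C)$ is the flow of residues of the diagonal part.

**Step 1: the spheres.** Let $(\mu,r)$ be near $(\lambda,0)$. For a half $h$ of an edge $e$, put $n_h=\mu_e^2-r_e^2\ne0$. Number the half-edges at a vertex $1,2,3$, and consider the equation
$$n_1s^2+(n_1+n_2-n_3)s+n_2=0.\tag{6.1}$$
At $(\lambda,0)$ its discriminant is $\prod(\lambda_1\pm\lambda_2\pm\lambda_3)$. This is non-zero, for otherwise a diagonal representation of the pants group would have the same boundary traces as $\rho$. So (6.1) has two distinct non-zero roots, holomorphic in $(\mu,r)$. Choose one root $s$ and put
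$$(\theta_1,\theta_2,\theta_3)=(1,\ s,\ -1-s),\qquad(\omega_1,\omega_2,\omega_3)=\Big(n_1,\ \frac{n_2}s,\ -n_1-\frac{n_2}s\Big).$$
Then $\theta_h\omega_h=n_h$ for each $h$. The three matrices
$$R_h=\begin{pmatrix}r_h&\theta_h\\ \omega_h&-r_h\end{pmatrix}$$
sum to zero, and $R_h$ has eigenvalues $\pm\mu_e$.

Let $A_v$ be the form on $S_v$ with simple poles at the marked points and these residues. The triples $(\theta_h)$ and $(\omega_h)$ are independent, because $s^2=n_2/n_1$ would make $s$ a double root. So the off-diagonal entries of $A_v$ are independent sections of a line bundle of degree one. They have no common zero.

**Step 2: the nodes.** Put $k_e=\operatorname{diag}(c_e,c_e^{-1})$, where $c_e$ is a holomorphic square root of $-\theta_{e^-}/\theta_{e^+}$. Then $k_e^{-1}R_{e^-}k_e=-R_{e^+}$. So the $A_v$ define a twisted system on $X_0$.

Its off-diagonal entries are sections of $K\otimes\mathcal L$ and $K\otimes\mathcal L^{-1}$. Here $\mathcal L$ is the line bundle, defined on every $X_t$, with transition constant $c_e^{-2}$ at $e^-$ and $1$ at $e^+$.

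We can arrange that $H^0(X_0,\mathcal L^{\pm1})=0$. A section is constant on each sphere. So a non-zero section exists only if $\prod_ec_e^{2z_e}=1$ for every integral cycle $z$ of $\mathcal G$. Fix a simple cycle. Up to sign, this product is the product over its vertices of the ratios $\theta_h/\theta_{h'}$, where $h,h'$ are the incoming and outgoing half-edges. At one vertex, number these half-edges $1$ and $2$, so that the ratio is $s^{\pm1}$. The two roots of (6.1) at that vertex give different products. Choose one for which the product is not $1$ at $(\lambda,0)$.

By semicontinuity, duality and Riemann–Roch, $h^0(X_t,K\otimes\mathcal L^{\pm1})=g-1$ for all parameters near $(0,\lambda,0)$. Grauert's theorem extends the off-diagonal entries holomorphically from $t=0$ to sections $\theta(t,\mu,r)$ and $\omega(t,\mu,r)$. We obtain twisted systems
$$A(t,\mu,r)=\begin{pmatrix}\alpha(t,r)&\theta\\ \omega&-\alpha(t,r)\end{pmatrix}.$$
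Take $\mathcal O$ relatively compact in their domain of definition, and so small that $\theta$ and $\omega$ have no common zero. Proposition 4.1 now gives a system with monodromy $\rho$ for every $r\in\mathcal B$ and every large $N$.

**Step 3: the period problem.** Let $\Delta$ be a diagonal solution of $d\Delta=\Delta\,\alpha H$, continued across the overlaps using the same $k_e$. Let $\chi$ be its diagonal monodromy, and put
$$\psi=\log|\chi_{11}|\in H^1(\Sigma,\mathbb R).$$

Restrict to real $r$. Then $\psi(\gamma_e)=\operatorname{Re}(2\pi ir_e)=0$, so $\psi$ is a linear form on $Z(\mathbb R)=H_1(\mathcal G,\mathbb R)$. Represent each cycle $z$ of an integral basis by a fixed loop in $\Sigma$, made of arcs and of paths in the $P_v$. Then
$$\psi(z)=\operatorname{Re}\oint\alpha-\sum_ez_e\log|c_e|.$$
The last sum and the integrals inside the $P_v$ are uniformly bounded. By (4.1), the integral along the arc of $e$ is $r_e\tau_e+O(1)$. Hence (4.3) gives
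$$\psi(z)=-N\sum_e\kappa_er_ez_e+O(1).$$

Identify $Z(\mathbb R)$ with its dual by the positive definite form $\sum\kappa_er_ez_e$. Then $\psi=-Nr+b_N(r)$, where $b_N$ is continuous on $\mathcal B\cap Z(\mathbb R)$ and bounded independently of $N$. For large $N$, the map $r\mapsto b_N(r)/N$ sends this ball into itself. By Brouwer's theorem it has a fixed point. At that point $\psi=0$, so $\chi$ takes values in $U(1)$.

**Step 4: the front.** Let $E$ solve the full twisted system, with monodromy $\rho$. Put $\mathcal E=E\Delta^{-1}$. The factors $k_e$ cancel, so $\mathcal E$ is a holomorphic map $\widetilde X_t\to SL_2(\mathbb C)$. It satisfies
$$\mathcal E^{-1}d\mathcal E=\Delta\begin{pmatrix}0&\theta\\ \omega&0\end{pmatrix}\Delta^{-1},\qquad\mathcal E(\gamma z)=\rho(\gamma)\mathcal E(z)\chi(\gamma)^{-1}.$$
So $\mathcal E$ is a Legendrian immersion, and its projection is a $\rho$-equivariant flat front. By (4.3), infinitely many non-isomorphic complex structures occur.

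**Step 5: singularities.** We show that almost every parallel front has only cuspidal edges and swallowtails. Let $\omega,\theta$ now denote the forms of $\mathcal E$. Neither vanishes identically, since $|\omega|^2+|\theta|^2$ cannot be flat. At each zero of $Q$ exactly one of them vanishes, so such a point is never singular.

Elsewhere, choose $z=x+iy$ with $Q=dz^2$, and write $\theta/\omega=e^w$ and $u=\operatorname{Re}w$. The singular sets of the parallel fronts are the level sets of $u$. In this coordinate, [KRSUY, Theorem 1.1] says that a singular point is a cuspidal edge if $u_y\ne0$. It is a swallowtail if $u_y=0$, $w'\ne0$ and $u_{yy}\ne0$.

The meromorphic function $(w')^2=(d\log(\theta/\omega))^2/Q$ has poles at the zeros of $Q$, so it is not constant. Thus $w'$ and $w''$ have isolated zeros, and these lie on countably many levels of $u$. Away from them, $\{u_y=0\}$ is a smooth curve. At a point of this curve where $u_{yy}=0$, its tangent is $\partial_y$. Such a point is therefore critical for the restriction of $u$ to the curve. By Sard's theorem, almost every level avoids these points. This proves Theorem A. ∎

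**Proof of Corollary A′.** A torsion-free discrete subgroup of $PSL_2(\mathbb C)$ lifts to $SL_2(\mathbb C)$ [Cu]. It is elementary exactly when it is abelian. Hyperbolic manifolds are aspherical, so homotopy classes of maps correspond to conjugacy classes of homomorphisms. The first assertion now follows from Theorem A. For the second, map $\pi$ onto a Schottky subgroup of rank two. ∎

## 7. Complete flat fronts: proof of Theorem C

We use the following facts from [GMM, KUY], recalled in [KRUY2, §1]. A complete flat front is defined on a compact Riemann surface $X$ minus finitely many ends. If the ends are regular, its hyperbolic Gauss maps $G,G_*$ are meromorphic on $X$. The map $(G,G_*)$ is an immersion away from the ends. A complete regular end is embedded exactly when $(G,G_*)$ is also an immersion there. If this holds at all $n$ ends, then $\deg G+\deg G_*=n$.

Conversely, let $G,G_*$ be non-constant meromorphic functions on a Riemann surface, nowhere equal and with no common branch point. Suppose that
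$$\zeta=\frac{dG}{G-G_*}$$
has at most simple poles and purely imaginary periods. Then $G,G_*$ are the Gauss maps of a flat front [KUY, §2], with
$$\omega=-\xi^{-2}dG,\qquad\theta=\frac{\xi^2\,dG_*}{(G-G_*)^2},\qquad\xi=\exp\int\zeta.\tag{7.1}$$

### Necessity

The map $(G,G_*):X\to\mathbb P^1\times\mathbb P^1$ is an immersion. So $X$ is an unbranched cover, of some degree $k$, of the normalization of its image. If the image has bidegree $(a,b)$, then $k(a+b)=n$. By adjunction, the normalization has genus at most $(a-1)(b-1)$. Therefore
$$g-1\le k(ab-a-b)\le\frac{n^2}{4k}-n\le\frac{n^2}4-n,$$
which is the required inequality.

### Sufficiency

For $n=1$ take a horosphere. For $n\ge2$ put $a=\lfloor n/2\rfloor$ and $b=\lceil n/2\rceil$. The hypothesis says that $g\le(a-1)(b-1)$.

**Step 1: a grid of lines.** Choose distinct non-zero *real* numbers $p_1,\dots,p_a$ and distinct non-zero *purely imaginary* numbers $q_1,\dots,q_b$. Let $C_\varepsilon\subset\mathbb P^1\times\mathbb P^1$ be the curve defined by the polynomial
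$$F_\varepsilon=\prod_i(x-p_i)\prod_j(y-q_j)\cdot\Big(1-\sum_{i,j}\frac{\varepsilon_{ij}}{(x-p_i)(y-q_j)}\Big).$$
The curve $C_0$ is a grid of $n$ lines. Its dual graph is the complete bipartite graph, which has first Betti number $(a-1)(b-1)$. Choose a connected spanning subgraph $S$ with first Betti number $g$.

Near a node $e=(p_i,q_j)$, the Morse lemma with parameters gives holomorphic coordinates $(u,v)$ in which $F_\varepsilon=uv-t_e(\varepsilon)$. Differentiating the critical value shows that $dt_e(0)$ is a non-zero multiple of $d\varepsilon_{ij}$. So the $t_e$ are coordinates on the parameter space.

We shall take $G=\delta x$ and $G_*=1/y$ with $\delta>0$ small. Then
$$\zeta=-\delta\varphi,\qquad\varphi=\frac{y\,dx}{1-\delta xy}.$$
Fix a closed bidisc $\mathbb D=\{|x|,|y|\le R\}$ containing all the nodes in its interior. For small complex $\delta$, the form $\varphi$ is holomorphic on $\mathbb D$ and $d\varphi$ vanishes nowhere there.

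Near $e$, write $\varphi=f_1du+f_2dv$. On the curve this equals $(uf_1-vf_2)\,du/u$. By (4.1),
$$\varphi=\sigma_e\frac{du}u+d\beta_e,\qquad\sigma_e=t_e\big((\partial_vf_1-\partial_uf_2)(0,0)+O(t_e)\big),\tag{7.2}$$
where $\beta_e$ is holomorphic in $u$, $v$ and the parameters. Since $d\varphi\neq0$, the factor multiplying $t_e$ is a unit. So $(\sigma,\delta)$ are holomorphic coordinates on the parameters.

Let $\eta>0$ be small. Take
$$\delta=\eta,\qquad \sigma_e=0\ \ (e\notin S),\qquad \sigma_e\in[\eta/2,\,2\eta]\ \ (e\in S).$$
Exactly the nodes in $S$ are smoothed. The normalization $X$ of the curve is therefore connected of genus $g$, and $(G,G_*)$ immerses it.

**Step 2: the periods.** Let $X^\circ$ be the part of $X$ over $\mathbb D$. Its first homology is generated by the circles around the necks and by loops following the cycles of $S$. The periods of $\varphi$ on the circles are $\pm2\pi i\sigma_e$, which are imaginary.

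Use the point $x=0$ as a base point on each nearly horizontal piece, and $y=0$ on each nearly vertical piece. For $e=(p_i,q_j)\in S$, join the corresponding horizontal base point to the vertical one by a path through the neck $e$. Outside the neck, let it be a small deformation of a fixed path in $C_0$ avoiding the nodes. By (7.2), the real part of the integral of $\varphi$ along this path is
$$I_e=\sigma_e\log\sigma_e+h_e(\sigma,\delta),$$
where $h_e$ is smooth in the real parameters near $(0,0)$.

At $(0,0)$, the integral is that of $y\,dx$ along $y=q_j$ from $x=0$ to $x=p_i$, followed by a vertical path. So $h_e(0,0)=\operatorname{Re}(p_iq_j)=0$, and hence $h_e=O(\eta)$. It follows that
$$I_e-\eta\log\eta=\begin{cases}\ \ \tfrac12\eta|\log\eta|+O(\eta)>0&\text{if }\sigma_e=\eta/2,\\ -\eta|\log\eta|+O(\eta)<0&\text{if }\sigma_e=2\eta.\end{cases}$$
By the Poincaré–Miranda theorem, there is $\sigma\in[\eta/2,2\eta]^S$ with $I_e=\eta\log\eta$ for all $e\in S$.

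A cycle of $S$ passes from horizontal to vertical pieces as often as in the opposite direction. So these contributions cancel, and all periods of $\zeta$ on $X^\circ$ are imaginary.

**Step 3: the ends.** On $X^\circ$ we have $|\delta xy|<1$, so $G\ne G_*$. The complement of $X^\circ$ consists of $n$ discs.

On a nearly horizontal disc, $1/x$ is a coordinate and $y$ is close to some $q_j\neq0$. By Rouché's theorem, $1/x-\delta y$ has exactly one zero there. This zero is simple and is not at $x=\infty$. On a nearly vertical disc the same argument applies to $1/y-\delta x$. Thus $G=G_*$ at exactly $n$ points, each a simple zero of $G-G_*$. We remove these points.

The form $\zeta$ has at most simple poles at the removed points. Its other poles are the poles of $G$, where it has residue $-1$. The period of $\zeta$ around the boundary of each disc is imaginary, so the residue at each removed point is real. Hence all periods of $\zeta$ are imaginary. We obtain a flat front of genus $g$ with $n$ regular ends.

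**Step 4: completeness.** Let $z$ be a coordinate centred at an end. The residue of $\zeta$ there is the real number $c=G'/(G'-G_*')$, evaluated at $z=0$. So $|\xi|\asymp|z|^c$.

If $c\ge\frac12$, then $G'(0)\ne0$, and (7.1) gives $|\omega|\asymp|z|^{-2c}|dz|$. If $c\le\frac12$, then $G_*'(0)\ne0$, and $|\theta|\asymp|z|^{2c-2}|dz|$. In both cases
$$\max(|\omega|,|\theta|)\ge\text{const}\cdot|dz/z|.$$

The ratio $|\theta/\omega|$ has a limit in $[0,\infty]$ at each end. Pass to a parallel front for which none of these limits equals $1$. Near every end we then have
$$ds\ge\big||\omega|-|\theta|\big|\ge\text{const}\cdot|dz/z|.$$
So the front is complete. Its ends are embedded because $(G,G_*)$ is an immersion on all of $X$. This proves Theorem C. ∎

## References

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[BD] I. Biswas, S. Dumitrescu, *The monodromy map from differential systems to character variety is generically immersive*, arXiv:2002.05927.

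[BDHH1] I. Biswas, S. Dumitrescu, L. Heller, S. Heller, *Holomorphic $\mathfrak{sl}(2,\mathbb C)$-systems with Fuchsian monodromy*, arXiv:2104.04818.

[BDHH2] I. Biswas, S. Dumitrescu, L. Heller, S. Heller, *On the existence of holomorphic curves in compact quotients of $SL(2,\mathbb C)$*, arXiv:2112.03131.

[CDHL] G. Calsamiglia, B. Deroin, V. Heu, F. Loray, *The Riemann–Hilbert mapping for $\mathfrak{sl}_2$-systems over genus two curves*, arXiv:1602.02273.

[Cu] M. Culler, *Lifting representations to covering groups*, Adv. Math. 59 (1986).

[DLS] R. Detcherry, T. Le Fils, R. Santharoubane, *Compatible pants decompositions for $SL_2(\mathbb C)$-representations of surface groups*, arXiv:2210.09854.

[GKM] D. Gallo, M. Kapovich, A. Marden, *The monodromy groups of Schwarzian equations on closed Riemann surfaces*, Ann. of Math. 151 (2000).

[GMM] J. A. Gálvez, A. Martínez, F. Milán, *Flat surfaces in the hyperbolic 3-space*, Math. Ann. 316 (2000).

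[Gh] É. Ghys, *Déformations des structures complexes sur les espaces homogènes de $SL(2,\mathbb C)$*, J. reine angew. Math. 468 (1995).

[Gl] H. Gluck, *Almost all simply connected closed surfaces are rigid*, Lecture Notes in Math. 438 (1975).

[HT] A. Hatcher, W. Thurston, *A presentation for the mapping class group of a closed orientable surface*, Topology 19 (1980).

[Ji] M. Jimbo, *Monodromy problem and the boundary condition for some Painlevé equations*, Publ. RIMS 18 (1982).

[KRSUY] M. Kokubu, W. Rossman, K. Saji, M. Umehara, K. Yamada, *Singularities of flat fronts in hyperbolic space*, Pacific J. Math. 221 (2005).

[KRUY1] M. Kokubu, W. Rossman, M. Umehara, K. Yamada, *Flat fronts in hyperbolic 3-space and their caustics*, arXiv:math/0511012.

[KRUY2] M. Kokubu, W. Rossman, M. Umehara, K. Yamada, *Asymptotic behavior of flat surfaces in hyperbolic 3-space*, arXiv:0708.0300.

[KUY] M. Kokubu, M. Umehara, K. Yamada, *Flat fronts in hyperbolic 3-space*, Pacific J. Math. 216 (2004).

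[LF] T. Le Fils, *Pentagon representations and complex projective structures on closed surfaces*, arXiv:1911.04181.

[LM] Y. Lin, V. Marković, *Holomorphic curves in compact quotients of $SL(2,\mathbb C)$*, arXiv:2605.24943.

[Tr] M. Traizet, *Opening nodes on horosphere packings*, Trans. Amer. Math. Soc. 368 (2016).
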